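\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate,hyperref}

\title{A genus inequality for valued function fields in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\nat}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\ovl}{\overline}
\newcommand{\car}{\mathsf{char}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\ord}{\mathsf{ord}}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\Fr}{\mathsf{Fr}}
\newcommand{\dv}{\mathsf{div}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\ks}{\kappa_\sigma}
\renewcommand{\setminus}{\smallsetminus}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\swapnumbers
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{prop}[thm]{Proposition}
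\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{thm}

\begin{document}
\maketitle

\begin{abstract}
The genus inequality for valued function fields of curves is extended to smooth projective varieties of arbitrary dimension, in every characteristic. It follows that the canonical volume and the numerical dimension are constant in smooth projective families, also in positive and mixed characteristic. For a variety with torsion canonical class, at most one residually transcendental extension of the valuation has a residue field with a smooth projective model of non-negative Kodaira dimension. The base field is assumed to be discretely valued, or algebraically closed with arbitrary value group.

\medskip
\noindent
{\sc Classification (MSC 2020):} 12J20, 14D06, 14E99, 14G17, 14G45

\medskip
\noindent
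{\sc Keywords:} valuation, residue field extension, genus inequality, plurigenera, canonical volume, mixed characteristic
\end{abstract}

\section{Introduction}

This article compares a function field over a valued field with its residue fields.

Let $E$ be a field with a non-trivial valuation $v$, with value group $vE$ and residue field $Ev$. Let $F/E$ be finitely generated of transcendence degree $n$. An extension $w$ of $v$ to $F$ is called \emph{residually transcendental} if $Fw/Ev$ also has transcendence degree $n$. We write $\Omega_v(F)$ for the set of these extensions and $e(w)=[wF:vE]$ for the ramification index, which is finite. How large can the fields $Fw$ be, taken together?

For $n=0$ the answer is the Fundamental Inequality $\sum e(w)[Fw:Ev]\leq[F:E]$. For $n=1$, Ohm's Ruled Residue Theorem \cite{Ohm} says that all $Fw/Ev$ are ruled when $F/E$ is. The genus inequality of Mathieu, Matignon and Green--Matignon--Pop \cite{Mth,Mat,GMP} bounds the sum of the genera of the fields $Fw$ by the genus of $F/E$. Becher, Gupta and Mishra \cite{BGM} proved that for an elliptic curve and $v(6)=0$ at most one $Fw/Ev$ is non-ruled. Related bounds for curves are given in \cite{BG,BGr,GM}.

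In higher dimension the role of the genus is taken by the plurigenera. For a smooth projective variety $Y$ of dimension $n$ over a field and a divisor $D$ on $Y$, let $h^0(Y,D)$ be the dimension of $H^0(Y,\mc O(D))$ over that field. With $K_Y$ a canonical divisor, the \emph{volume} of $Y$ is
$$\vol(Y)=\limsup_{m\to\infty}\frac{h^0(Y,mK_Y)}{m^n/n!}\,.$$
It is positive if and only if $Y$ is of general type, and it equals $2g-2$ for a curve of genus $g\geq1$. The \emph{numerical dimension} $\ks(Y)$ of Nakayama \cite{Nak} is the largest $d\in\nat$ such that $\limsup h^0(Y,mK_Y+B)/m^d>0$ for some divisor $B$, and $-\infty$ if there is no such $d$. It is at least the Kodaira dimension $\kappa(Y)$. By a \emph{smooth model} of $Fw/Ev$ we mean a smooth projective variety over $Ev$ with function field $Fw$.

In characteristic zero, Siu \cite{Siu98,Siu02} proved that plurigenera are constant in smooth projective families. For a degeneration over a curve, Nakayama \cite{Nak} and Takayama \cite{Tak} showed that the sum of the plurigenera of the components is at most the plurigenus of the generic fibre. Both statements are false in positive residue characteristic; see \cite{KU,Suh}, and \cite{Bri} for pairs. Positive results there are known for surfaces \cite{KU,EH}, where they rest on the theory of minimal models.

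We show that the inequality holds in every characteristic once a twist by a fixed divisor is allowed. Our main result is Theorem \ref{main}:

\begin{thm*}
Assume that $v$ is discrete or that $E$ is algebraically closed. Let $F$ be the function field of a smooth projective geometrically integral variety $X$ of dimension $n\geq1$ over $E$. Let $w_1,\dots,w_r\in\Omega_v(F)$ be distinct, and let $Y_i$ be a smooth model of $Fw_i/Ev$ for $1\leq i\leq r$.
\begin{enumerate}[$(a)$]
\item For any divisors $B_i$ on $Y_i$ there is a divisor $B$ on $X$ such that
$$\sum_{i=1}^r e(w_i)\,h^0(Y_i,mK_{Y_i}+B_i)\;\leq\;h^0(X,mK_X+B)\quad\text{for all }m\in\nat.$$
\item We have $\sum_{i=1}^r e(w_i)\,\vol(Y_i)\leq\vol(X)$, and $\ks(Y_i)\leq\ks(X)$ for all $i$.
\item If $K_X$ is torsion, then $\ks(Y_i)\geq0$ for at most one $i$.
\end{enumerate}
\end{thm*}

The case of good reduction gives an asymptotic form of Siu's theorem in all characteristics (Corollary \ref{families}). To our knowledge it is new in positive and mixed characteristic for $n\geq3$.

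\begin{cor*}
In a smooth projective family of geometrically connected varieties over a connected noetherian scheme, the volume and the numerical dimension are constant. In particular, if one fibre is of general type, then all fibres are.
\end{cor*}

Part $(c)$ is an analogue of the uniqueness statement of \cite{BGM} for abelian and Calabi--Yau varieties. For surfaces with torsion canonical class and algebraically closed residue field, it says that at most one residue field is non-ruled. In residue characteristic zero, $(c)$ can be obtained from the minimal model program, see \cite{NX}; for varieties with good reduction, compare \cite{MM}.

The proof combines two known methods. The first is Siu's induction, in the form given by P\u{a}un \cite{Pau}, which lifts a pluricanonical form by adding one canonical divisor at a time. The second is the lifting of sections that are traces from all alterations. It was developed in \cite{Sch,BST,BMP,TY} and relies on vanishing theorems of Hochster--Huneke and Bhatt. Such sections usually form a proper subspace, so a loss is to be expected at each step of the induction. We observe that no loss occurs: up to linear equivalence, the induction only meets finitely many divisors on $Y$, and these can be made so ample that all sections are traces. In positive residue characteristic we use neither semistable reduction nor a resolution of any model of $X$.

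The theorem has three limitations. It assumes that the residue fields have smooth models, which is known if $Ev$ has characteristic zero, or if $Ev$ is perfect and $n\leq3$ \cite{CP}. It does not cover non-discrete valuations on fields that are not algebraically closed. Finally, it gives no information on non-ruled residue fields with $\ks=-\infty$, such as those of conics without rational point.

\section{Canonical forms and their residues}\label{S:forms}

In this section we recall the duality theory that we need and state the vanishing theorem on which the proof rests. Varieties are integral.

Up to Proposition \ref{complete}, $R$ is a complete discrete valuation ring with uniformiser $\pi$, fraction field $E$, valuation $v$ and algebraically closed residue field $k$. We fix $n\geq1$.

Let $Z$ be a projective variety of dimension $n$ over $k$. Its dualising sheaf $\omega_Z$ is torsion-free of rank one. For a line bundle $\mc N$, the space $H^0(Z,\omega_Z\otimes\mc N)$ is dual to $H^n(Z,\mc N^{-1})$. A generically finite surjective morphism $g:Z'\to Z$ of projective varieties has a trace map $\tr_g:g_*\omega_{Z'}\to\omega_Z$, which is dual to pull-back on $H^n$. It is surjective at the generic point, even if $g$ is inseparable, and it is injective if $g$ is birational.

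Let $F/E$ be a finitely generated separable extension of transcendence degree $n$. The valuations in $\Omega_v(F)$ are discrete. We normalise them to have value group $\zz$, so that $w(\pi)=e(w)$. An \emph{$R$-model} of $F$ is a normal integral scheme $\mc X$, projective and flat over $R$, with function field $F$. Since $R$ is excellent, finitely many rational maps to projective $R$-schemes become morphisms on some $R$-model, namely the normalisation of their graph.

Let $w\in\Omega_v(F)$, and let $x_1,\dots,x_n\in\mc O_w$ have algebraically independent residues. If $(1:x_1:\dots:x_n)$ is a morphism on $\mc X$, then the centre of $w$ is a prime divisor with local ring $\mc O_w$. Hence any finitely many elements of $\Omega_v(F)$ are given by prime divisors on a common $R$-model.

Let $\omega^\bullet_{\mc X}$ be the relative dualising complex of $\mc X/R$. Its lowest cohomology sheaf $\omega_{\mc X}$ lies in degree $-n$. It is reflexive of rank one, with generic stalk $\omega_F=\bigwedge^n\Omega_{F/E}$. For a prime divisor with valuation $u$ and for $\eta\in\omega_F^{\otimes m}$, let $\ord_u(\eta)$ be the order of $\eta$ as a rational section of $\omega_{\mc X}^{\otimes m}$. For $w\in\Omega_v(F)$ we set
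$$\lambda_w(\eta)=\ord_w(\eta)+m\,.$$
Up to normalisation, this is the weight function of \cite{MN}.

For a prime divisor $D$ in the special fibre, adjunction gives a \emph{residue map} $\omega_{\mc X}(D)\to\omega_D$. At the generic point of $D$ it is surjective with kernel $\omega_{\mc X}$. Orders and residues depend only on a neighbourhood of the generic point of the divisor, and they are compatible with \'etale pull-back. In particular they do not depend on the $R$-model.

\begin{lem}\label{obstruction}
Let $\mc X$ be an $R$-model, $D$ a prime divisor in its special fibre and $\mc N$ a line bundle on $\mc X$. Let $\rho\in H^0(D,\omega_D\otimes\mc N)$, viewed as a linear form on $H^n(D,\mc N^{-1})$. If $\rho(\alpha|_D)=0$ for every $R$-torsion element $\alpha\in H^n(\mc X,\mc N^{-1})$, then $\rho$ is the residue of a global section of $\omega_{\mc X}(D)\otimes\mc N$.
\end{lem}

\begin{proof}
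For coherent $\mc F$, Grothendieck duality identifies $\Ext^i(\mc F,\omega^\bullet_{\mc X})$ with $\Ext^i_R(R\Gamma(\mc X,\mc F),R)$. Applied to
$0\to\mc N^{-1}(-D)\to\mc N^{-1}\to\mc N^{-1}|_D\to0$, it gives an exact sequence
$$H^0(\mc X,\omega_{\mc X}(D)\otimes\mc N)\to H^0(D,\omega_D\otimes\mc N)\xrightarrow{\ \partial\ }\Ext_R^{1-n}(R\Gamma(\mc X,\mc N^{-1}),R),$$
where the first map is the residue. As $R$ is a discrete valuation ring, the group $\Ext_R^{1-n}(R\Gamma(\mc X,\mc F),R)$ contains
$$\Ext^1_R(H^n(\mc X,\mc F),R)=\Hom_R(H^n(\mc X,\mc F)_{\mathsf{tors}},E/R),$$
functorially in $\mc F$, with equality if $\mc F$ is killed by $\pi$. Identifying $k$ with $\pi^{-1}R/R$, we see that $\partial(\rho)$ is the map $\alpha\mapsto\rho(\alpha|_D)$ on torsion elements. Hence $\partial(\rho)=0$.
\end{proof}

\begin{thm}\label{vanishing}
Let $\mc X$ be an $R$-model and $\mc N$ a globally generated line bundle on $\mc X$ which is big on the generic fibre. Let $\alpha\in H^n(\mc X,\mc N^{-1})$ be $R$-torsion. Then there is a projective, generically finite, surjective morphism $\mc X'\to\mc X$, with $\mc X'$ integral, such that $\alpha$ pulls back to $0$.
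\end{thm}

\begin{proof}
Suppose that $\car(k)>0$. Let $\mc X^+$ be the absolute integral closure of $\mc X$, that is, the limit of its finite covers inside an algebraic closure of $F$. Since $\mc N$ is semiample and big over $R$, we have
$$H^i\big(R\Gamma_{\mfm_v}R\Gamma(\mc X^+,\mc N^{-1})\big)=0\quad\text{for }i<\dim\mc X=n+1.$$
This is due to Bhatt \cite{Bh20} in mixed characteristic and to Hochster--Huneke and Bhatt \cite{HH,Bh12} in equal characteristic; see \cite[Corollary 3.7]{BMP}. For $i=n$ it shows that $H^n(\mc X^+,\mc N^{-1})\to H^n(\mc X^+,\mc N^{-1})[\pi^{-1}]$ is injective. So $\alpha$ vanishes on $\mc X^+$, and hence on some finite cover.

Suppose that $\car(k)=0$, and let $\mc X'\to\mc X$ be a projective resolution of singularities. By Kawamata--Viehweg vanishing in the form of \cite{Mur}, we have $H^i(\mc X',\omega_{\mc X'}\otimes\mc N)=0$ for $i>0$. By duality, $H^n(\mc X',\mc N^{-1})$ is the $R$-dual of $H^0(\mc X',\omega_{\mc X'}\otimes\mc N)$, so it is torsion-free.
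\end{proof}

\section{Stable divisors}

Let $Y$ be a smooth projective variety of dimension $n$ over $k$. We call a divisor $L$ on $Y$ \emph{stable} if, for every generically finite surjective morphism $g:Z\to Y$ from a projective variety, the trace map
$$H^0(Z,\omega_Z\otimes g^*\mc O(L))\to H^0(Y,\omega_Y(L))$$
is surjective. This depends only on the linear equivalence class of $L$. The two statements of this section are variants of results in \cite{Sch,BST,BMP}, and we prove them in the form needed here.

\begin{prop}\label{stable}
There is an ample divisor $H$ on $Y$ such that every divisor $L$ with $L-H$ nef is stable.
\end{prop}

\begin{proof}
If $\car(k)=0$, then every divisor is stable. Indeed, we may replace $Z$ by a resolution, and then the trace of the pull-back of a form is its multiple by $\deg(g)$.

Let $\car(k)=p>0$. For a projective variety $Z$ let $\Phi_Z:\Fr_*\omega_Z\to\omega_Z$ be the trace of the absolute Frobenius. These maps commute with the maps $\tr_g$. In local parameters $y=(y_1,\dots,y_n)$ at a closed point of $Y$, and for $q=p^s$, the map $\Phi_Y^s$ sends $y^a\,dy$ to $y^{(a+1)/q-1}dy$ if $q$ divides all $a_i+1$, and to $0$ otherwise. In particular $\Phi_Y$ is surjective. Let $\mc B$ be its kernel.

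By Fujita's vanishing theorem \cite{Fuj}, there is an ample divisor $H$ such that $H^1(Y,\mc B(L))=0$ whenever $L-H$ is nef. Fix such an $L$. The same vanishing holds for all divisors $p^iL$. Hence
\begin{equation}\label{frob}
\Phi_Y^s:H^0(Y,\omega_Y(p^sL))\to H^0(Y,\omega_Y(L))\quad\text{is surjective for all }s.
\end{equation}

Let $g:Z\to Y$ be generically finite and surjective. The image $\mc M\subseteq\omega_Y$ of $\tr_g$ is non-zero and is mapped into itself by $\Phi_Y$. Consider a non-zero germ $f\,dy$ of $\mc M$ at a closed point. Choose a monomial $y^a$ occurring in the expansion of $f$, and $q=p^s$ greater than all $a_i$. Then $\Phi_Y^s(y^{q-1-a}f\,dy)$ generates $\omega_Y$ at that point. Thus $\mc M=\omega_Y$.

Since $L$ is ample, Serre vanishing now shows that the trace map
$$H^0(Z,\omega_Z\otimes g^*\mc O(p^sL))\to H^0(Y,\omega_Y(p^sL))$$
is surjective for large $s$. Its composite with \eqref{frob} is surjective and factors, via $\Phi_Z^s$, through $H^0(Z,\omega_Z\otimes g^*\mc O(L))$. Hence $L$ is stable.
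\end{proof}

\begin{prop}\label{lift}
Let $\mc X$ be an $R$-model, $D$ a prime divisor in its special fibre and $g:D\to Y$ a birational morphism. Let $\mc N$ be a globally generated line bundle on $\mc X$, big on the generic fibre, such that $\mc N|_D=g^*\mc O(L)$ for a stable divisor $L$ on $Y$. Then every $\rho\in H^0(Y,\omega_Y(L))$ is the residue of a global section of $\omega_{\mc X}(D)\otimes\mc N$, where we identify $g_*\omega_D$ with its image in $\omega_Y$.
\end{prop}

\begin{proof}
As $L$ is stable, $\rho=\tr_g(\rho_D)$ for some $\rho_D\in H^0(D,\omega_D\otimes\mc N)$. As $g$ is birational, $\rho_D$ is unique.

Let $\alpha\in H^n(\mc X,\mc N^{-1})$ be $R$-torsion, and choose $\mc X'\to\mc X$ as in Theorem \ref{vanishing}. This morphism is finite over the generic point of $D$. Hence there is a projective variety $Z\subseteq\mc X'$ which maps onto $D$ and is generically finite over it. By stability, $\rho$ is the trace along $Z\to D\to Y$ of a section $\rho_Z$ of $\omega_Z\otimes\mc N$. By uniqueness, the trace of $\rho_Z$ on $D$ is $\rho_D$. Therefore
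$$\rho_D(\alpha|_D)=\rho_Z(\alpha|_Z)=0\,,$$
and Lemma \ref{obstruction} applies.
\end{proof}

\section{Lifting pluricanonical forms from the residue field}

In this section we prove the lifting theorem from which all our results follow. Let $F$ be the function field of a smooth projective geometrically integral variety $X$ of dimension $n$ over $E$. We fix a finite set $W\subseteq\Omega_v(F)$, an element $w\in W$ and a smooth model $Y$ of $Fw/k$. For a divisor $L$ on $Y$, let
$$\mc L(L)=\{t\in Fw^\times\mid\dv(t)+L\geq0\}\cup\{0\}\,.$$
Note that $\mc L(L-\dv(s))=s\,\mc L(L)$ for $s\in Fw^\times$. The product of two $k$-subspaces of $Fw$ means the span of the products of their elements.

Let $U$ consist of the elements of $W\setminus\{w\}$ and the $\zz$-valuations of $F$ given by the prime divisors of $X$. A \emph{$U$-divisor} is a map $C:U\to\zz$ with finite support. To it we associate
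$$\Lambda(C)=\{\,\ovl h\mid h\in\mc O_w\text{ and }u(h)+C(u)\geq0\text{ for all }u\in U\,\}\subseteq Fw\,.$$
This is a $k$-subspace, and $\Lambda(C)\Lambda(C')\subseteq\Lambda(C+C')$. Every finite-dimensional subspace of $Fw$ lies in $\Lambda(C)$ for some $C$.

We fix $\theta\in\omega_F$ with $\lambda_w(\theta)=0$. Its residue $\ovl\theta$ is a non-zero rational $n$-form on $Y$, and we take $K_Y=\dv(\ovl\theta)$. Let $K$ be the $U$-divisor $u\mapsto\ord_u(\theta)$.

\begin{lem}\label{step}
Let $L$ be a very ample stable divisor on $Y$ and $t_0,\dots,t_N$ a basis of $\mc L(L)$. Let $C$ be a $U$-divisor and $\ell$ a positive integer which is invertible in $k$. If $t_0^\ell,\dots,t_N^\ell\in\Lambda(\ell C)$, then
$$\mc L(K_Y+L)\subseteq\Lambda(K+C)\,.$$
\end{lem}

\begin{proof}
Choose $f_i\in\mc O_w$ with $\ovl{f_i}=t_i^\ell$ and $u(f_i)+\ell C(u)\geq0$ for all $u\in U$. In the henselisation of $(F,w)$ there are elements $\tau_i$ with $\tau_i^\ell=f_i$ and $\ovl{\tau_i}=t_i$. Set $F'=F(\tau_0,\dots,\tau_N)$, and let $w'$ be the valuation on $F'$ induced from the henselisation. Then $F'/F$ is separable, $w'$ has local degree one over $w$, and $F'w'=Fw$. Since the $f_i$ are units in $\mc O_w$, the integral closure of $\mc O_w$ in $F'$ is \'etale over $\mc O_w$.

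Choose an $R$-model $\mc X$ of $F$ whose generic fibre maps onto $X$ and on which all elements of $W$ are given by prime divisors. Then so are all elements of $U$. Choose an $R$-model $\mc X'$ of $F'$ with a morphism $\varphi:\mc X'\to\mc X$, on which $(\tau_0:\dots:\tau_N)$ is a morphism to $\mathbb P^N_R$. Let $\mc N\subseteq F'$ be the line bundle generated by the $\tau_i$, and let $D$ be the prime divisor of $w'$.

On $D$, the morphism to $\mathbb P^N_R$ is given by $(t_0:\dots:t_N)$. Since $L$ is very ample, it is a birational morphism $g:D\to Y\subseteq\mathbb P^N_k$, and $\mc N|_D=g^*\mc O(L)$. The image of $\mc X'$ in $\mathbb P^N_R$ is flat over $R$ and contains $Y$, so its generic fibre has dimension $n$. Thus $\mc N$ is big on the generic fibre.

Let $\rho\in\mc L(K_Y+L)$. By Proposition \ref{lift}, there is $h'\in F'$ such that $h'\theta$ is a global section of $\omega_{\mc X'}(D)\otimes\mc N$ with residue $\rho\ovl\theta$. Set $h=\mathsf{Tr}_{F'/F}(h')$.

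At every extension of $w$ to $F'$, the $\tau_i$ are units and $\theta$ has a simple pole. Hence $h'$ lies in $\mc O_{w'}$, with residue $\rho$, and it has positive value at all other extensions of $w$. As $w'$ has local degree one, we obtain $h\in\mc O_w$ and $\ovl h=\rho$.

Let $u\in U$, and choose $z\in F$ with $u(z)=C(u)$. The elements $z\tau_i$ are integral over $\mc O_u$, and $D$ does not lie over $u$. Hence $zh'\theta$ is a section of $\omega_{\mc X'}$ over $\mc O_u$. The morphism $\varphi$ is finite over $\mc O_u$, and its trace maps $\varphi_*\omega_{\mc X'}$ to $\omega_{\mc X}$ there. Therefore $\ord_u(zh\theta)\geq0$, that is, $u(h)+K(u)+C(u)\geq0$. This shows that $\rho\in\Lambda(K+C)$.
\end{proof}

We now iterate this lemma. It is essential that $L$ and $C$ in the next statement do not depend on $m$.

\begin{thm}\label{lifting}
Let $L$ be a very ample stable divisor on $Y$ and $C$ a $U$-divisor with $\mc L(L)\subseteq\Lambda(C)$. Then for all $m\in\nat$ we have
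$$\mc L(mK_Y+L)\cdot\mc L(K_Y+L)\;\subseteq\;\Lambda\big((m+1)K+2C\big)\,.$$
\end{thm}

\begin{proof}
Fix $m\in\nat$ and a non-zero element $s\in\mc L(mK_Y+L)$. By Proposition \ref{stable} and Serre vanishing, we can choose a positive integer $a$, depending on $m$, such that the following hold:
\begin{enumerate}[$(i)$]
\item $aL+jK_Y$ is very ample and stable for $0\leq j\leq m$.
\item $\mc L(aL)=\mc L(L)^a$.
\item $\mc L((a+1)L+mK_Y)=\mc L(aL+mK_Y)\cdot\mc L(L)$.
\end{enumerate}
For $\ell\in\nat$ set $C_\ell=\ell(mK+C)+aC$. We claim that
\begin{equation}\label{tower}
s^\ell\,\mc L(aL)\subseteq\Lambda(C_\ell)\quad\text{for all }\ell\in\nat.
\end{equation}
For $\ell=0$ this follows from $(ii)$. Assume that it holds for some $\ell$. Let $0\leq j<m$. By $(i)$, we may apply Lemma \ref{step} with exponent $1$ to the divisor $aL+jK_Y-\ell\,\dv(s)$. This gives the implication
$$s^\ell\mc L(aL+jK_Y)\subseteq\Lambda(C_\ell+jK)\ \Rightarrow\ s^\ell\mc L(aL+(j+1)K_Y)\subseteq\Lambda(C_\ell+(j+1)K).$$
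After $m$ steps we obtain $s^\ell\mc L(aL+mK_Y)\subseteq\Lambda(C_\ell+mK)$. We multiply by $\mc L(L)\subseteq\Lambda(C)$ and use $(iii)$ to get
$$s^{\ell+1}\mc L(aL)\subseteq s^\ell\mc L((a+1)L+mK_Y)\subseteq\Lambda(C_\ell+mK+C)=\Lambda(C_{\ell+1}).$$
This proves \eqref{tower}.

It remains to remove the dependence on $a$. Choose $\ell\geq a$ invertible in $k$, and let $t_0,\dots,t_N$ be a basis of $\mc L(L)$. By \eqref{tower},
$$(st_i)^\ell=(s^\ell t_i^a)\cdot t_i^{\ell-a}\in\Lambda\big(C_\ell+(\ell-a)C\big)=\Lambda\big(\ell(mK+2C)\big).$$
The elements $st_i$ form a basis of $\mc L(L-\dv(s))$, and $L-\dv(s)$ is very ample and stable. Lemma \ref{step} with exponent $\ell$ yields $s\,\mc L(K_Y+L)\subseteq\Lambda((m+1)K+2C)$.
\end{proof}

For a divisor $B$ on $X$ and $m\in\nat$, let $V_m(B)\subseteq\omega_F^{\otimes m}$ be the space of rational $m$-canonical forms on $X$ with poles bounded by $B$. Its dimension over $E$ is $h^0(X,mK_X+B)$.

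\begin{cor}\label{forms}
Let $B_Y$ be a divisor on $Y$. There exist a divisor $B$ on $X$ and $c\in\nat$ with the following property. For every $m\in\nat$, setting $d=h^0(Y,mK_Y+B_Y)$, there are $\eta_1,\dots,\eta_d\in V_{m+1}(B)$ such that:
\begin{enumerate}[$(i)$]
\item $\lambda_w(\sum a_j\eta_j)=0$ for all $a_1,\dots,a_d\in R$ which do not all lie in $\pi R$.
\item $\lambda_u(\eta_j)\geq m-c$ for all $u\in W\setminus\{w\}$ and $1\leq j\leq d$.
\end{enumerate}
\end{cor}

\begin{proof}
Choose a very ample stable divisor $L$ such that $\mc L(L-B_Y)$ and $\mc L(K_Y+L)$ are non-zero, and choose $C$ with $\mc L(L)\subseteq\Lambda(C)$. By Theorem \ref{lifting}, the space $\Lambda((m+1)K+2C)$ has dimension at least $d$. So there are $h_1,\dots,h_d\in\mc O_w$ with $k$-linearly independent residues such that the forms $\eta_j=h_j\theta^{m+1}$ satisfy $\ord_u(\eta_j)\geq-2C(u)$ for all $u\in U$. Then $(i)$ holds. Let $B$ be the restriction of $2C$ to the prime divisors of $X$, and let $c$ bound $2C$ from above on $W\setminus\{w\}$. Then $\eta_j\in V_{m+1}(B)$ and $(ii)$ holds.
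\end{proof}

\section{The genus inequality}

We first treat the complete case and then reduce the other cases to it. For the rest of the article, $X$ is a smooth projective geometrically integral variety of dimension $n\geq1$ over $E$, with function field $F$. We consider distinct $w_1,\dots,w_r\in\Omega_v(F)$ with smooth models $Y_1,\dots,Y_r$ of their residue fields, and we write $e_i=e(w_i)$.

\begin{prop}\label{complete}
Assume that $v$ is complete and discrete and that $Ev$ is algebraically closed.
\begin{enumerate}[$(1)$]
\item For any divisors $B_i$ on $Y_i$ there is a divisor $B$ on $X$ such that $\sum_i e_i\,h^0(Y_i,mK_{Y_i}+B_i)\leq h^0(X,mK_X+B)$ for all $m\in\nat$.
\item If $K_X$ is torsion, then $\ks(Y_i)\geq0$ for at most one $i$.
\end{enumerate}
\end{prop}

\begin{proof}
$(1)$ We apply Corollary \ref{forms} with $W=\{w_1,\dots,w_r\}$ to each $w_i$ and $B_i$. We may take the same divisor $B_0$ on $X$ and the same constant $c$ for all $i$. For a given $m$ we obtain forms $\eta_{ij}\in V_{m+1}(B_0)$, where $1\leq j\leq h^0(Y_i,mK_{Y_i}+B_i)$.

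By weak approximation, for each $i$ and $0\leq\gamma<e_i$ there is $g_{i\gamma}\in F^\times$ with $w_i(g_{i\gamma})=\gamma$ and $w_l(g_{i\gamma})\geq c+e_l$ for all $l\neq i$. Let $B_0'$ be a divisor on $X$ such that $B_0'+\dv(g_{i\gamma})\geq B_0$ for all $i$ and $\gamma$. It does not depend on $m$, and all forms $g_{i\gamma}\eta_{ij}$ lie in $V_{m+1}(B_0')$. We claim that they are $E$-linearly independent. Then $(1)$ holds with $B=B_0'+K_X$.

Consider $\sum a_{i\gamma j}\,g_{i\gamma}\eta_{ij}$ with coefficients in $R$, at least one of which is a unit, say one with first index $l$. Each term with $i\neq l$ has $\lambda_{w_l}$-value at least $e_l$. For fixed $\gamma$, the $\lambda_{w_l}$-value of $g_{l\gamma}\sum_j a_{l\gamma j}\eta_{lj}$ equals $\gamma$ if some $a_{l\gamma j}$ is a unit, and it is at least $e_l$ otherwise. Hence the whole sum has $\lambda_{w_l}$-value less than $e_l$, so it is non-zero.

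$(2)$ Choose $N\geq1$ and a form $\Theta\in\omega_F^{\otimes N}$ without zeros or poles on $X$. Suppose that $\ks(Y_1)\geq0$ and $\ks(Y_2)\geq0$. For a non-zero pluricanonical form $\eta$ set
$$\delta(\eta)=\tfrac1{e_2}\lambda_{w_2}(\eta)-\tfrac1{e_1}\lambda_{w_1}(\eta)\,.$$
Then $\delta$ is additive on products. It is bounded on the non-zero elements of each space $V_j(B)$, because any two norms on a finite-dimensional vector space over a complete field are equivalent.

Since $\ks(Y_1)\geq0$, Corollary \ref{forms} gives $B$ and $c$ such that, for infinitely many $m$, there is a non-zero $\eta\in V_{m+1}(B)$ with $\delta(\eta)\geq(m-c)/e_2$. Write $m+1=qN+j$ with $0\leq j<N$. Then $\eta/\Theta^q\in V_j(B)$, so $\delta(\eta)-q\,\delta(\Theta)$ is bounded independently of $m$. It follows that $\delta(\Theta)>0$. Exchanging $w_1$ and $w_2$, we obtain $\delta(\Theta)<0$, a contradiction.
\end{proof}

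The numbers $h^0$ are invariant under extension of the ground field. Further, every divisor on a base change of $X$ is bounded above, up to linear equivalence, by a multiple of a given ample divisor of $X$. Hence $\vol$ and $\ks$ are invariant under extension of the ground field, and in $(1)$ it suffices to find $B$ after such an extension.

\begin{prop}\label{discrete}
The statements of Proposition \ref{complete} hold whenever $v$ is discrete.
\end{prop}

\begin{proof}
Set $k=Ev$. By \cite[Theorem 29.1]{Mats} and completion, there is a complete discrete valuation ring $R'\supseteq\mc O_v$ with the same uniformiser whose residue field is an algebraic closure $\ovl k$ of $k$. Let $E'$ be its fraction field and $F'$ the function field of $X_{E'}$.

Let $w=w_i$. Choose $x_1,\dots,x_n\in\mc O_w$ with algebraically independent residues. After adding suitable elements of $\mfm_w$, we may assume that $F/E(x_1,\dots,x_n)$ is separable. Then $\mc O_w$ is a localisation of a finite algebra over the Gauss valuation ring, so it is essentially of finite type over $\mc O_v$.

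Hence $\mc O_w\otimes_{\mc O_v}R'$ is a noetherian domain with fraction field $F'$. Its quotient by a uniformiser of $w$ is $Fw\otimes_k\ovl k$, which is the product of the function fields of the components of $Y_i\times_k\ovl k$. Localising, we obtain for each component a residually transcendental valuation on $F'$ which extends $w$, has ramification index $e_i$ over $E'$, and has this component as a smooth model of its residue field.

The valuations obtained from all $i$ and all components are distinct. We apply Proposition \ref{complete} to them, and note that $h^0$ on $Y_i$ is the sum of the corresponding numbers on the components.
\end{proof}

\begin{prop}\label{closed}
The statements of Proposition \ref{complete} hold whenever $E$ is algebraically closed.
\end{prop}

\begin{proof}
Here $vE$ is divisible and $Ev$ is algebraically closed, so $e_i=1$. Let $w=w_i$, and let $x_1,\dots,x_n\in\mc O_w$ lift a separating transcendence basis of $Fw/Ev$. By the Generalized Stability Theorem \cite{Kuh}, the field $E(x_1,\dots,x_n)$ with the Gauss valuation is defectless. Hence the henselisation of $(F,w)$ is unramified over that of $E(x_1,\dots,x_n)$. It follows that $\mc O_w$ is the local ring of a smooth integral affine $\mc O_v$-scheme $\mc U_i$ at a generic point of its special fibre; see also \cite{KK}. We may assume that this fibre is integral.

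For $i\neq l$ choose $f_{il}\in F$ which lies in exactly one of $\mc O_{w_i}$ and $\mc O_{w_l}$, say in $\mc O_{w_i}$. After shrinking, $f_{il}$ is regular on $\mc U_i$, while $f_{il}^{-1}$ is regular on $\mc U_l$ and vanishes on its special fibre.

All these data are of finite presentation. Hence there is a finitely generated subring $A\subseteq\mc O_v$, with fraction field $E_0$ and with $\mathfrak p=A\cap\mfm_v\neq0$, such that the following hold:
\begin{enumerate}[$(i)$]
\item The $\mc U_i$ descend to smooth $A$-schemes, together with the functions $f_{il}^{\pm1}$ and their stated properties.
\item The variety $X$ and its birational maps to the generic fibres of the $\mc U_i$ are defined over $E_0$.
\item The varieties $Y_i$, their birational maps to the special fibres of the $\mc U_i$, and any finitely many given divisors on them are defined over the residue field of $\mathfrak p$.
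\end{enumerate}
Let $R_0$ be a discrete valuation ring of $E_0$ dominating $A_{\mathfrak p}$. The base change of $\mc U_i$ to $R_0$ is smooth with geometrically integral special fibre. It defines a residually transcendental valuation with ramification index $1$ on the function field of $X$ over $E_0$. A smooth model of its residue field is obtained from the descended variety $Y_i$ by extension of the ground field. The functions $f_{il}$ show that these $r$ valuations are distinct. Now Proposition \ref{discrete} applies.
\end{proof}

\section{Good reduction and non-ruled residue field extensions}

We can now state the main result and draw consequences for smooth families and for surfaces.

\begin{thm}\label{main}
Assume that $v$ is discrete or that $E$ is algebraically closed. Let $w_1,\dots,w_r\in\Omega_v(F)$ be distinct, and let $Y_i$ be a smooth model of $Fw_i/Ev$.
\begin{enumerate}[$(a)$]
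\item For any divisors $B_i$ on $Y_i$ there is a divisor $B$ on $X$ such that
$$\sum_{i=1}^r e(w_i)\,h^0(Y_i,mK_{Y_i}+B_i)\leq h^0(X,mK_X+B)\quad\text{for all }m\in\nat.$$
\item We have $\sum_{i=1}^r e(w_i)\,\vol(Y_i)\leq\vol(X)$, and $\ks(Y_i)\leq\ks(X)$ for all $i$.
\item If $K_X$ is torsion, then $\ks(Y_i)\geq0$ for at most one $i$.
\end{enumerate}
\end{thm}

\begin{proof}
Parts $(a)$ and $(c)$ are Propositions \ref{discrete} and \ref{closed}. The inequality for $\ks$ is immediate from $(a)$.

For the volumes, we apply $(a)$ with $B_i=0$. We may assume that $B$ is effective and very ample. Restriction to $B$ shows that
$$h^0(X,mK_X+B)\leq h^0(X,mK_X)+O(m^{n-1}).$$
The upper limit defining $\vol(Y_i)$ is a limit; see \cite{LM}. So we conclude by dividing by $m^n/n!$.
\end{proof}

\begin{cor}\label{families}
Let $S$ be a connected noetherian scheme and $\mc X\to S$ a smooth projective morphism with geometrically connected fibres. Then $\vol(\mc X_s)$ and $\ks(\mc X_s)$ do not depend on $s\in S$.
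\end{cor}

\begin{proof}
It suffices to compare a point of $S$ with a specialisation of it. After base change, we may assume that $S$ is the spectrum of a discrete valuation ring. Let $X$ be the generic fibre and $Y$ the special fibre. Then $Y$ is a smooth model of the residue field of a residually transcendental valuation. Hence $\vol(Y)\leq\vol(X)$ and $\ks(Y)\leq\ks(X)$, by Theorem \ref{main}.

Conversely, let $H$ be a relatively ample divisor on $\mc X$. By semicontinuity, $h^0(X,mK_X+bH)\leq h^0(Y,mK_Y+bH)$ for all $m,b\in\nat$. This gives the opposite inequalities.
\end{proof}

\begin{cor}\label{kodaira}
Let $X$ and $Y$ be the generic and the special fibre of a smooth projective scheme with geometrically connected fibres over a discrete valuation ring. If $\kappa(X)=\ks(X)$, then $\kappa(Y)=\ks(Y)=\kappa(X)$.
\end{cor}

\begin{proof}
By semicontinuity and Corollary \ref{families}, we have $\kappa(X)\leq\kappa(Y)\leq\ks(Y)=\ks(X)$.
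\end{proof}

In characteristic zero, the equality $\kappa(X)=\ks(X)$ holds if $X$ is geometrically uniruled or has a good minimal model, and in particular if $n\leq3$; see \cite{Nak}. For these varieties, good reduction modulo a prime thus preserves the Kodaira dimension.

\begin{cor}\label{surfaces}
Let $n=2$. Assume that $E$ is algebraically closed, or that $v$ is discrete and $Ev$ is algebraically closed.
\begin{enumerate}[$(a)$]
\item If $K_X$ is torsion, then $Fw/Ev$ is non-ruled for at most one $w\in\Omega_v(F)$.
\item At most $\vol(X)$ elements $w\in\Omega_v(F)$ have a residue field of general type.
\end{enumerate}
\end{cor}

\begin{proof}
Every residue field has a smooth model $Y$. By the classification of surfaces in arbitrary characteristic \cite{Bad}, $Y$ is non-ruled if and only if $\kappa(Y)\geq0$. If $Y$ is of general type, then $\vol(Y)$ is a positive integer, namely the self-intersection of the canonical class of its minimal model. Now Theorem \ref{main} applies.
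\end{proof}

Part $(a)$ covers abelian, K3, Enriques and bielliptic surfaces, with no condition on the residue characteristic. We end with three examples on the form of Theorem \ref{main}.

\begin{ex}
Let $k$ be algebraically closed and $E=k(\!(\pi)\!)$. Let $Z$ be a smooth projective variety over $k$ with an automorphism $\sigma$ of order $e$, where $e$ is invertible in $k$. Let $X$ be the twist of $Z_E$ by $\sigma$ and the cyclic extension $E'=E(\pi^{1/e})$. The constant model defines a valuation on $FE'=E'(Z)$. The Galois group of $FE'/F$ fixes this valuation and acts faithfully on its residue field $k(Z)$. Hence its restriction $w$ to $F$ satisfies $e(w)=e$ and $Fw=k(Z)^\sigma$.

If $\langle\sigma\rangle$ acts freely, then $Y=Z/\langle\sigma\rangle$ is a smooth model of $Fw$ and $e(w)\vol(Y)=\vol(X)$. So the coefficients in Theorem \ref{main}$(b)$ cannot be increased.

If $Z$ is an abelian surface and $\sigma=-1$, then $X$ is an abelian surface and $Fw$ is the function field of a Kummer surface. Thus the exceptional extension in Corollary \ref{surfaces}$(a)$ can be ramified. For elliptic curves with $v(6)=0$ this does not happen, by \cite{BGM}.
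\end{ex}

\begin{ex}
A non-classical Enriques surface $Y$ in characteristic $2$ has trivial canonical class, and it lifts to an Enriques surface $X$ in characteristic zero \cite{Lie}. For odd $m$ we have $h^0(Y,mK_Y)=1$ and $h^0(X,mK_X)=0$. Hence in Theorem \ref{main}$(a)$ one cannot take $B=0$, even if all $B_i$ are $0$ and $m$ is large.
\end{ex}

\begin{ex}
In Theorem \ref{main}$(c)$, the condition $\ks(Y_i)\geq0$ cannot be weakened to non-ruledness. The genus one curve $y^2=-(x^2+t^2)(x^2+1)$ over $\mathbb R(\!(t)\!)$ has two residually transcendental valuations whose residue field is that of the real conic without rational point; see the final example of \cite{BGM}.
\end{ex}

\end{document}
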